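# The Goldberg–Milnor conjecture for polynomials without irrationally indifferent cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldberg and Milnor conjectured that the basin of a parabolic cycle of a polynomial can be made attracting by a small perturbation that preserves the topological dynamics on the Julia set. We prove this for every polynomial without irrationally indifferent cycles, and for every polynomial with locally connected Julia set. We also prove it for every rational map whose parabolic cycle is not accumulated by a recurrent critical orbit. The proof runs a pinching deformation backwards, replacing weak hyperbolicity by an area estimate.

## 1. Introduction

**Conjecture** (Goldberg–Milnor [GM], 1993). *If a polynomial has a parabolic cycle, then an arbitrarily small perturbation converts its immediate basin into an attracting basin, in such a way that the two polynomials are topologically conjugate on their Julia sets.*

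### Previous results

Haïssinsky [H2] proved the conjecture for geometrically finite polynomials with connected Julia set. Here *geometrically finite* means that every critical point in the Julia set has finite orbit. Cui and Tan [CT] treated all geometrically finite rational maps; see also Kawahira [Ka].

Recently Gao, Gao and Peng proved the analogue for rational maps with Cantor Julia set [GGP1] and for "simple parabolic maps" [GGP2]. Both classes have a completely invariant parabolic basin, and both proofs rely on rigidity theorems. For polynomials, I know of no earlier result beyond the geometrically finite case.

### New results

**Main Theorem.** *Let $f$ be a rational map of degree $d\ge2$, and let $\mathcal P$ be a nonempty union of parabolic cycles. Assume one of the following.*

- **(a)** *$f$ is a polynomial, and no component of its filled Julia set that meets $\mathcal P$ contains an irrationally indifferent periodic point.*
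- **(b)** *$f$ is a polynomial with locally connected Julia set.*
- **(c)** *$\mathcal P$ is disjoint from the $\omega$-limit set of every recurrent critical point.*

*Then for all large $T$ there are a rational map $g_T$ of degree $d$ and a homeomorphism $H_T$ of the sphere with these properties.*

1. *$g_T\to f$ and $H_T\to\mathrm{id}$ uniformly as $T\to\infty$.*
2. *$H_T(J(f))=J(g_T)$, and $H_T\circ f=g_T\circ H_T$ on $J(f)$. On the Fatou components not attracted to $\mathcal P$, the map $H_T$ is a conformal conjugacy.*
3. *The cycles $H_T(\mathcal P)$ are repelling. Each cycle of immediate basins of $\mathcal P$, of period $q$, is mapped onto the immediate basin of an attracting cycle with multiplier $e^{-q/T}$.*
4. *If $f$ is a polynomial, so is $g_T$.*

In (a) the Julia set may be disconnected or not locally connected. Critical points may be infinitely renormalizable, or recurrent with orbits accumulating on $\mathcal P$. Case (c) contains all geometrically finite maps.

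I do not prove the conjecture in full. A counterexample would have to violate (a), (b) and (c) simultaneously.

The three cases follow from one criterion. Put $X=f^{-1}(\mathcal P)\setminus\mathcal P$. This is a finite subset of $J(f)$ containing no periodic point. Call a set $E$ **safe** if the closure of $\bigcup_{k\ge0}f^k(E)$ misses $X$. Compact subsets of the Fatou set are safe, since their orbits can accumulate on $J(f)$ only at parabolic periodic points. A **pullback of order $k$** of a connected set $E$ is a component of $f^{-k}(E)$.

Call $\mathcal P$ **tame** if:

- **(T1)** $\mathcal P$ has arbitrarily small open neighbourhoods with safe boundary.
- **(T2)** $X$ has a neighbourhood in which every simply connected domain has only simply connected pullbacks.

Condition (T2) is automatic for polynomials.

**Theorem A.** *If $\mathcal P$ is tame, conclusions 1–4 hold.*

**Theorem B.** *Each of (a), (b), (c) implies that $\mathcal P$ is tame.*

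### Method

We start from the pinching scheme of Bullett and Haïssinsky [BH], which builds on [HT]. One defines a degenerating complex structure in a model and spreads it by the dynamics. One then finds an annulus whose modulus stays bounded below, and pulls it back with bounded degree. In [BH, HT], weak hyperbolicity provides such pullbacks throughout the Julia set.

We use this scheme to open a parabolic point, as in the plumbing of [CT]. Bounded-degree pullbacks are needed only at points whose orbits come close to $X$, and tameness provides them. Each contains a definite proportion of points that come no closer, which makes the dilatation exponentially integrable. The annulus estimate and the area estimate depend on each other, so we prove them together by induction.

Exponentially integrable dilatation [Da] was used in the opposite direction by Haïssinsky [H1], assuming that the relevant repelling point is off the postcritical set. We also use the ideas of nice sets (see [RL]) and of pulling back holes (see [PR]).

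Distances and areas $|\cdot|$ are spherical unless stated otherwise. Constants may depend on $f$, but never on the parameters $T$ and $N$ below.

## 2. Local coordinates and pullbacks

### 2.1. Depth

We use the standard Fatou coordinates and sepals; see [Mi, §10] and [CT, §2]. All petals are taken in a small neighbourhood of $\mathcal P$ on which $f$ is injective and whose closure misses $X$.

There is a union $\Pi$ of disjoint attracting petals, one for each attracting direction, with $f(\Pi)\subset\Pi$. A coordinate $\omega$ maps each petal conformally onto
$$\Omega=\{\operatorname{Re}w>r_0\}\cup\{|\operatorname{Im}w|>r_0\}$$
and satisfies $\omega\circ f=\omega+1$. A point tends to $\mathcal P$ as $\omega\to\infty$.

Each repelling direction has a petal with a coordinate $\zeta$ onto $\{\operatorname{Re}\zeta<0\}$, and $\zeta\circ f=\zeta+1$ where $\operatorname{Re}\zeta<-1$. For a large constant $r_1$, let $S$ and $S^+$ be the unions of the half-strips $|\operatorname{Im}\zeta|\le r_1$ and $|\operatorname{Im}\zeta|\le r_1+1$. Then:

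- $\Pi\cup S\cup\mathcal P$ is a neighbourhood of $\mathcal P$.
- Points with $|\operatorname{Im}\zeta|\ge r_1$ lie in $\Pi$. There $\omega-\zeta$ is bounded and $d\omega/d\zeta$ is close to $1$.
- On $\Pi\cap S^+$, both $|\operatorname{Im}\omega|$ and $\operatorname{Re}\omega$ are bounded above.

Write $\|w\|=\max(|\operatorname{Re}w|,|\operatorname{Im}w|)$. Near $\mathcal P$, define the **depth** $\tau$ to be $\|\omega\|$ on $\Pi\setminus S$. Interpolate linearly along the vertical segments of $S$, and put $\tau=\infty$ on $\mathcal P$.

For $n\ge n_*$, with $n_*$ large, the set $\{\tau>n\}$ consists of one Jordan domain around each point of $\mathcal P$. These domains shrink to $\mathcal P$ as $n\to\infty$. Put $\tau=n_*$ outside $\{\tau>n_*\}$. Then $\tau$ is continuous, and for some $A>n_*$,
$$|\tau+\operatorname{Re}\zeta|<A\quad\text{on }S^+. \tag{1}$$

Let $V$ be an open neighbourhood of $\mathcal P$ with $\overline V\subset\{\tau>4A\}$. For an integer $n\ge1$, put
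$$V[n]=\{\tau>n+A\}\setminus\{z\in S:f^n(z)\notin V\}.$$
This is an open neighbourhood of $\mathcal P$, and every $y\in\partial V[n]$ satisfies
$$y\in\Pi,\qquad\text{or}\qquad y,\dots,f^n(y)\in S\ \text{ and }\ f^n(y)\in\partial V. \tag{2}$$
Indeed, a boundary point $y\notin\Pi$ is interior to $S$, so $f^n(y)\in\overline V$. By (1), its first $n$ iterates lie in $S$ and $\tau(y)>n+A$. Hence $f^n(y)\notin V$.

### 2.2. Pullbacks of bounded degree

From here to the end of Section 5, assume that $\mathcal P$ is tame. Fix $V$ as above with safe boundary. Choose a union $O$ of small disjoint discs around the points of $X$ such that:

- (T2) holds in $O$;
- $\overline O$ misses $\Pi$, $S$ and the forward orbit of $\partial V$;
- $O\cap f^{-1}(\Pi)$ contains no critical point and no iterate of a critical point.

The last condition can be met because each orbit has at most one point in $f^{-1}(\Pi)\setminus\Pi$.

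For large real $n$, take the components of $V[\lfloor n\rfloor]$ that meet $\mathcal P$ and fill in their holes. Call the union $V_n$. It consists of one simply connected domain around each point of $\mathcal P$. By (1) there is a constant $B$ with
$$\{\tau\ge n+B\}\subset V_n\subset\{\tau>n\}. \tag{3}$$

Fix $n_0$ large; in particular, the components of $f^{-1}\{\tau>n_0-2\}$ that meet $X$ should be compactly contained in $O$. For $n\ge n_0$, put
$$U_n=O\cap f^{-1}(V_n).$$
This consists of one simply connected domain around each point of $X$. By (2), $f^k(\partial U_n)$ misses $\overline O$ for every $k\ge1$. This gives the following property.

**Nesting.** *If $W$ is a pullback of positive order of a connected subset of $O$, and $n\ge n_0$, then either $\overline W\subset U_n$ or $\overline W\cap\overline U_n=\emptyset$.*

Put $n_1=n_0+B$ and $D=d^{2d-2}$.

**Lemma 1.**

(i) *Suppose that $k\ge0$ is the first time at which $f^k(z)\in U_n$. Let $W\ni z$ be the corresponding pullback of a component of $U_n$. Then $\deg(f^k|_W)\le D$, and $f^j(W)\cap U_n=\emptyset$ for $j<k$.*

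(ii) *There is a compact set $L$, with $\overline U_{n_1}\subset L\subset U_{n_0}$, that meets each component of $U_{n_0}$ in a continuum and has the following property. Suppose that $k\ge0$ is the first time at which $f^k(z)\in L$. Let $W\ni z$ be the corresponding pullback of a component of $U_{n_0}$. Then $\deg(f^k|_W)\le D$, and $f^j(W)\cap U_{n_1}=\emptyset$ for $j<k$.*

*Proof.* Write $W_j=f^j(W)$. Both disjointness statements follow from nesting. All $W_j$ are simply connected, so for the degree bounds it suffices to show that no critical point $c$ lies in $W_i\cap W_j$ with $i<j<k$.

In (i), such a point would give $f^{k-j}(c)\in W_{i+k-j}\cap U_n$, contradicting disjointness.

For (ii), consider each critical point $c$ whose orbit visits $U_{n_0}$ at least twice. Let $e$ and $e+r$ be its first two visit times. Let $W_c$ be the pullback of order $r$ of a component of $U_{n_0}$ that contains $f^e(c)$. By nesting, $\overline W_c\subset U_{n_0}$. Choose $L$ to contain $\overline U_{n_1}$ and these finitely many sets $\overline W_c$.

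Suppose $c\in W_i\cap W_j$ with $i<j<k$. Then $c$ visits $U_{n_0}$ at times $k-j$ and $k-i$, so $i+e+r\le k$. The set $W_{i+e+r}$ meets $U_{n_0}$, hence lies in it. Therefore $W_{i+e}\subset W_c\subset L$. Since $i+e<k$, this contradicts the choice of $k$. ∎

## 3. The deformation

### 3.1. The model

Let $\Sigma=\{\operatorname{Re}u\le1,\ |\operatorname{Im}u|\le\pi/2\}$. Define an orientation-preserving homeomorphism $\Theta:\mathbb C\to\mathbb C$ as follows.

- On $\Sigma$, put $\Theta(u)=e^{-u}$.
- For $s\ge2$, map the part of the square $\|u\|=s$ outside $\Sigma$ at constant speed onto the left half of the circle $|w|=e^s$, matching the endpoints.
- What remains is a bounded polygon, with a bi-Lipschitz boundary map onto a piecewise smooth Jordan curve without cusps. Extend quasiconformally.

In the second region, regard $u$ as a function of $s=\log|w|$ and $\vartheta=\arg w$. Then $\partial_\vartheta u$ is tangent to the square and has length $(8s-\pi)/\pi$. The vector $\partial_su$ is bounded and has normal component $1$. Hence the dilatation satisfies
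$$\operatorname{Dil}\Theta(u)\le C(1+\|u\|). \tag{4}$$
Also $\log|\Theta(u)|=\|u\|$ whenever $\|u\|\ge2$.

Let $T$ be large and put $\Theta_T=\Theta(\omega/T)$ on $\Pi$. The homeomorphism
$$w\longmapsto T\,\Theta^{-1}\big(e^{-1/T}\Theta(w/T)\big)-1$$
of $\mathbb C$ is the identity on $\{\operatorname{Re}w\le T-1,\ |\operatorname{Im}w|\le\pi T/2\}$. It therefore preserves $\Omega$. Transport it to each petal by $\omega$ and extend by the identity. This gives a homeomorphism $\chi$ of the sphere.

Set $F=f\circ\chi$. It is a branched cover of degree $d$, equal to $f$ on $S^+$ and outside $\Pi$. It tends uniformly to $f$ as $T\to\infty$. Moreover $F(\Pi)\subset\Pi$, and
$$\Theta_T\circ F=e^{-1/T}\Theta_T\quad\text{on }\Pi. \tag{5}$$

### 3.2. Spreading the complex structure

Let $\sigma_0$ be the pullback of the standard complex structure by $\Theta_T$ on $\Pi$, and the standard structure elsewhere. For $N\ge1$, put
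$$\sigma_N=\sigma_0\ \text{ on }\Pi,\qquad \sigma_N=f^*\sigma_{N-1}\ \text{ off }\Pi.$$
For $N<0$, let $\sigma_N$ be standard. The definitions give:

- **(S1)** $F^*\sigma_N=\sigma_{N+1}$ for $N\ge0$.
- **(S2)** $f^*\sigma_{N-1}=\sigma_N$ on $S^+\cap\{\operatorname{Re}\zeta<-1\}$, for every integer $N$.
- **(S3)** $(f^k)^*\sigma_{N-k}=\sigma_N$ wherever $f^{k-1}(z)\notin\Pi$, for $1\le k\le N$.

The structure $\sigma_0$ is standard outside
$$\Pi_T=\{z\in\Pi:\omega(z)\notin T\Sigma\}\subset\{\tau>T\}.$$
Every preimage of a point of $\Pi_T$ lies in $\Pi$ or in $O$. Define
$$\delta_N(z)=\max\big(\{0\}\cup\{\tau(f^{k+1}(z)):0\le k<N,\ f^k(z)\in O\}\big).$$
We call $\tau(f^{k+1}(z))$ the depth of the visit to $O$ at time $k$. By (4),
$$\operatorname{Dil}\sigma_N\le C(1+\tau/T)\ \text{ on }\Pi,\qquad \operatorname{Dil}\sigma_N\le C(1+\delta_N/T)\ \text{ off }\Pi. \tag{6}$$

Thus, for $N\ge0$, the structure $\sigma_N$ defines a Riemann surface on the complement of the finite set $f^{-N}(\mathcal P)$. We check below that its ends are punctures.

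Choose the coordinate on the sphere so that $0,1,\infty\in\Pi$. Uniformization then gives a homeomorphism $h_N$ of the sphere that fixes $0,1,\infty$ and carries $\sigma_N$ to the standard structure. It is locally quasiconformal off a finite set. For $N<0$, put $h_N=\mathrm{id}$.

Write $\mathbf I(N,\varepsilon)$ for the statement that $h_j$ is uniformly within $\varepsilon$ of the identity for every $j<N$. It holds trivially for $N=0$.

**Lemma 2 (one good annulus).** *There are $\varepsilon_1,c_1>0$ with the following property. Let $T$ be large, $N\ge0$ and $a\ge2T$, and assume $\mathbf I(N,\varepsilon_1)$. Then the extremal distance in $\sigma_N$ between $\{\tau\le a\}$ and $\{\tau\ge a+T/4\}$ is at least $c_1$.*

*Proof.* Let $\mathcal A=\{a<\tau<a+T/4\}$. On $\mathcal A\setminus S$, use the $\sigma_N$-conformal metric $\rho_0=T|d\Theta_T/\Theta_T|$. Its area is $O(T^2)$, and $\tau=T\log|\Theta_T|$ is $1$-Lipschitz for it.

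For integers $m\ge0$, put
$$Q_m=S^+\cap\{-m-4\le\operatorname{Re}\zeta\le-m-1\}.$$
Choose $\varepsilon_1\le1$ so that two points in a component of $Q_0$ at $\zeta$-distance $1$ have spherical distance at least $3\varepsilon_1$.

For $m\ge1$, let $\rho_m$ be the pullback to $Q_m$ of the spherical metric by $h_{N-m}\circ f^m$. It is $\sigma_N$-conformal by (S2), and its area is at most $4\pi$. An arc in $Q_m$ whose endpoints are at $\zeta$-distance $1$ has $\rho_m$-length at least $\varepsilon_1$.

By (1), we can choose $O(T)$ indices $m\ge1$ so that each unit $\zeta$-disc centred in $S\cap\mathcal A$ lies in one of the chosen $Q_m$. Let $\rho$ be the maximum of $\rho_0$ and the chosen $\rho_m$, each extended by zero. Its area is $O(T^2)$.

A curve crossing $\mathcal A$ contains at least $cT$ disjoint subarcs on each of which $\tau$ changes by $2A+2$. A subarc missing $S$ has $\rho$-length at least $1$. A subarc meeting $S$ at $y$ must, by (1), leave the unit $\zeta$-disc about $y$, so it has length at least $\varepsilon_1$. The curve therefore has length at least $c\varepsilon_1T$, and the lemma follows. ∎

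We can now check the punctures. The case $N=0$ of Lemma 2 uses no uniformizing map. It gives infinitely many disjoint nested annuli of modulus at least $c_1$ around each point of $\mathcal P$, so these points are punctures for $\sigma_0$. By (S2), $\sigma_N=\sigma_0$ near $\mathcal P$. By (S3), every other end is a finite cover of one of these ends. Hence all the $h_N$ exist.

## 4. The area estimate

**Lemma 3.** *Fix an open rectangle $R$, a compact segment $I\subset R$, a closed disc $\Delta\subset R$, and $\mu>0$. There is $c>0$ with the following property.*

*Let $W\subset\widehat{\mathbb C}\setminus\{0,\infty\}$ be a simply connected domain. Let $Y\subset W$ be a continuum at extremal distance at least $\mu$ from $\widehat{\mathbb C}\setminus W$. Let $\varphi:R\to\widehat{\mathbb C}\setminus\{0,\infty\}$ be univalent, and suppose that $\varphi(I)$ meets both $Y$ and $\widehat{\mathbb C}\setminus W$. Then every point of $Y$ is the centre of a disc in which $\varphi(\Delta)$ has relative area at least $c$.*

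*Proof.* By Koebe's theorems, both $|\varphi'|$ and $|\varphi|$ vary by a bounded factor on the convex hull of $I\cup\Delta$. For $|\varphi|$ we use that $\varphi$ omits $0$. So the spherical derivative there is comparable to a single number $r$. This gives
$$\operatorname{diam}\varphi(I\cup\Delta)\le Cr,\qquad|\varphi(\Delta)|\ge r^2/C.$$

The complement of $W$ is a continuum containing $0$ and $\infty$. The standard extremal length estimate for two continua yields
$$\operatorname{diam}Y\le C(\mu)\operatorname{dist}(Y,\widehat{\mathbb C}\setminus W)\le C'r.$$
Hence a disc of radius $C''r$ about any point of $Y$ contains $\varphi(\Delta)$. ∎

Fix $\varepsilon_0\in(0,\varepsilon_1]$ with $3\varepsilon_0\le\operatorname{dist}(L,\widehat{\mathbb C}\setminus U_{n_0})$.

**Proposition 4.** *There is $\theta<1$ such that, for large $T$, for $N\ge0$ and for $n\ge2T$, the hypothesis $\mathbf I(N,\varepsilon_0)$ implies*
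$$|h_N\{\delta_N>n+T\}|\le\theta\,|h_N\{\delta_N>n\}|,$$
$$|h_N\{\tau>n+T\}|\le\theta\,|h_N\{\tau>n\}|.$$

*Proof.* Put $E=\{n<\delta_N\le n+T\}$. We will prove the following claim.

> If $\delta_N(z)>n+T$, then $h_N(z)$ is the centre of a disc in which $h_N(E)$ has relative area at least a fixed $c>0$.

The Hardy–Littlewood maximal inequality then gives $|h_N\{\delta_N>n+T\}|\le C|h_N(E)|$. This is the first assertion, with $\theta=C/(1+C)$.

**Two configurations.** Put $a=n+T/4$ and $b=n+3T/4$.

*The deep configuration.* By (3) and Lemma 2, the extremal distance from $\overline V_b$ to the complement of $V_a$ is at least $c_1$ in every $\sigma_j$ with $0\le j\le N$. Let
$$R=\{0<\operatorname{Re}u<1,\ |\operatorname{Im}u|<1\},\quad I=[\tfrac18,\tfrac78],\quad\Delta=\{|u-\tfrac78|\le\tfrac1{16}\}.$$
Embed $R$ in any attracting petal by the equation $\Theta_T=-\exp(n/T+u)$. This embedding is conformal for $\sigma_0$, and $\tau=n+T\operatorname{Re}u$ on its image. For large $T$, the image of $\Delta$ lies in $V_b$, and the left endpoint of $I$ lies outside $V_a$.

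*The fixed configuration.* For $j<N$, the sets $h_j(L)$ and $h_j(\widehat{\mathbb C}\setminus U_{n_0})$ are at distance at least $\varepsilon_0$. Their extremal distance is therefore at least $\varepsilon_0^2/4\pi$. In the coordinate $\omega$ of any attracting petal, let
$$R'=\{n_0-2<\operatorname{Re}\omega<n_1+B+2,\ |\operatorname{Im}\omega|<1\},\qquad I'=[n_0-1,\ n_1+B+1].$$
Let $\Delta'$ be the closed disc of radius $1/2$ about the right endpoint of $I'$. On $R'$ we have $\tau=\operatorname{Re}\omega$, and $\sigma_0$ is standard there for large $T$. The disc $\Delta'$ lies in $V_{n_1}$, and the left endpoint of $I'$ lies outside $V_{n_0}$.

Two remarks apply to both configurations. First, the preimages of either rectangle near $X$ lie in $O\cap f^{-1}(\Pi)$, which misses the critical orbits. So every inverse branch passing through such a preimage is univalent on the whole rectangle. Second, pullbacks of subsets of $O$ miss $\Pi$, so their $h_N$-images omit $0$ and $\infty$.

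**Proof of the claim.** Suppose $\delta_N(z)>n+T$. Then $f^{k'}(z)\in U_b$ for some $k'<N$. Let $k\le k'$ be the first time at which $f^k(z)\in U_a$.

*Case 1: $f^{k+1}(z)\in\overline V_b$.* Let $W$ and $Y$ be the components containing $z$ of $f^{-(k+1)}(V_a)$ and $f^{-(k+1)}(\overline V_b)$. The domain $W$ is simply connected. By Lemma 1(i), $f^{k+1}$ has degree at most $dD$ on it.

Pulling back a metric multiplies its area by at most the degree. By (S3), the extremal distance in $\sigma_N$ from $Y$ to the complement of $W$ is thus at least $c_1/(dD)$.

The continuum $Y$ maps onto a component of $\overline V_b$. So we can lift a deep rectangle by $f^{k+1}$ with the centre of $\Delta$ lifted into $Y$. The lift of $I$ leaves $W$, and the lift of $\Delta$ lies in $W$.

Consider a point in the lift of $\Delta$. Before time $k$ it avoids $U_a$, so its visits to $O$ have depth less than $a+B$. At time $k$ its visit has depth in $(n,n+T)$. Afterwards it stays in $\Pi$. Hence the lift of $\Delta$ lies in $E$. Lemma 3, applied to the $h_N$-images, proves the claim in this case.

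*Case 2: $f^{k+1}(z)\notin\overline V_b$.* Then $k<k'$. Since $U_b\subset L$, there is a first time $l\in(k,k']$ with $f^l(z)\in L$. Let $W$ and $Y$ be the components containing $z$ of $f^{-l}(U_{n_0})$ and $f^{-l}(L)$. Nesting gives
$$f^k(W)\subset U_a\setminus U_b. \tag{7}$$

Apply Lemma 1(i) to $z$, and Lemma 1(ii) to $f^{k+1}(z)$. Together with (7), they show that $f^l$ has degree at most $dD^2$ on $W$. Since $0<l<N$, the extremal distance in $\sigma_N$ from $Y$ to the complement of $W$ is at least $\varepsilon_0^2/(4\pi dD^2)$.

The set $f^l(Y)$ is a component of $L$, so it contains a component of $U_{n_1}$. We can therefore lift a rectangle $R'$ by $f^{l+1}$ with the centre of $\Delta'$ lifted into $Y$. The lift of $I'$ leaves $W$, and the lift of $\Delta'$ lies in $W$.

For a point in the lift of $\Delta'$, the visits to $O$ have depth:

- less than $a+B$ before time $k$, by Lemma 1(i);
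- in $(a,b+B)$ at time $k$, by (7);
- at most $n_1+B+2$ at times in $(k,l]$, by Lemma 1(ii) and the choice of $\Delta'$.

After time $l$ the point stays in $\Pi$. So the lift of $\Delta'$ lies in $E$, and Lemma 3 again proves the claim.

For the assertion about $\tau$, apply Lemma 3 directly to the $h_N$-images of the components of $V_a$, the components of $\overline V_b$, and the deep rectangles. The images of $\Delta$ lie in $\{n<\tau\le n+T\}$, and the maximal inequality applies as before. ∎

Iterating Proposition 4 and using (6), we obtain constants $\alpha,M>0$, independent of $T$ and $N$, such that
$$\mathbf I(N,\varepsilon_0)\quad\Longrightarrow\quad\int_{\widehat{\mathbb C}}\exp\big(\alpha\operatorname{Dil}h_N^{-1}\big)\le M. \tag{8}$$

## 5. Proof of Theorem A

Let $\mathcal H$ be the class of orientation-preserving homeomorphisms $h$ of the sphere that fix $0,1,\infty$, are locally quasiconformal off a finite set, and satisfy $\int\exp(\alpha\operatorname{Dil}h^{-1})\le M$. The following facts belong to the theory of David maps [Da]. We include the short proofs.

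**Lemma 5.**

(i) *The maps in $\mathcal H$ and their inverses form an equicontinuous family.*

(ii) *For every $\varepsilon>0$ there is $\eta(\varepsilon)>0$ such that, if $h\in\mathcal H$ and $\bar\partial h=0$ almost everywhere off a set of area less than $\eta(\varepsilon)$, then $h$ is within $\varepsilon$ of the identity.*

(iii) *$|h(E)|\to0$ as $|E|\to0$, uniformly for $h\in\mathcal H$.*

*Proof.* A change of variables gives
$$\int\|Dh\|^2=\int\operatorname{Dil}h^{-1}\le M/\alpha. \tag{9}$$

(i) By (9) and the length–area inequality, around any point there is a circle of radius between $r$ and $\sqrt r$ whose image has length $O((\log(1/r))^{-1/2})$. The three fixed points force the image of the enclosed disc to be small.

For the inverse, let $\kappa(t)$ be the mean of $\operatorname{Dil}h^{-1}$ on the circle of radius $t$ about a given point. Jensen's inequality gives $\int_0^1e^{\alpha\kappa(t)}t\,dt\le CM$. Hence $\kappa\le C(j+1)$ on at least half of each interval $[2^{-j-1},2^{-j}]$. By length–area, the $h^{-1}$-image of the annulus with radii $r<r'$ has modulus at least
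$$c\int_r^{r'}\frac{dt}{t\,\kappa(t)}.$$
This tends to infinity uniformly as $r\to0$. The normalization again gives equicontinuity.

(ii) Take a sequence in $\mathcal H$ for which the exceptional areas tend to zero. By (i), a subsequence converges uniformly to a homeomorphism. By (9) and Cauchy–Schwarz, the $\bar\partial$-derivatives tend to zero in $L^1$ in local charts. By Weyl's lemma the limit is conformal, so it is the identity.

(iii) Müller's theorem [Mü] says that the Jacobians of a $W^{1,2}$-bounded family of planar maps, if nonnegative, are locally bounded in $L\log L$. By (i) and (9), it applies in local charts. So the Jacobians are uniformly integrable. ∎

**Closing the induction.** Every $\sigma_N$ is standard outside the set $E_T$ of points whose first iterate in $\Pi$ (time zero allowed) lies in $\Pi_T$. These sets decrease to the empty set as $T\to\infty$. Take $T$ so large that $|E_T|<\eta(\varepsilon_0)$.

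If $\mathbf I(N,\varepsilon_0)$ holds, then $h_N\in\mathcal H$ by (8). Lemma 5(ii) then gives $\mathbf I(N+1,\varepsilon_0)$. Hence $h_N\in\mathcal H$ for every $N\ge0$. A further application of Lemma 5(ii) shows that
$$\sup_N\operatorname{dist}(h_N,\mathrm{id})\longrightarrow0\quad\text{as }T\to\infty. \tag{10}$$

**Convergence in $N$.** Fix $T$. Let $G_N$ be the set of points whose first entry time into $\Pi$ is finite and greater than $N$. Then $|G_N|\to0$.

For $N'>N$, the structures $\sigma_N$ and $\sigma_{N'}$ differ only on $G_N$, and $\sigma_N$ is standard there. It follows that $h_{N'}\circ h_N^{-1}$ belongs to $\mathcal H$ and is conformal almost everywhere off $h_N(G_N)$. By Lemma 5(iii) and (ii), the sequence $(h_N)$ is uniformly Cauchy. By Lemma 5(i), its limit $H_T$ is a homeomorphism, and the inverses converge too.

By (S1), the continuous map $h_N\circ F\circ h_{N+1}^{-1}$ is holomorphic off a finite set. It is therefore rational of degree $d$. So is the uniform limit
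$$g_T=H_T\circ F\circ H_T^{-1}.$$
Conclusion 1 follows from (10) and the convergence $F\to f$.

**The dynamics of $g_T$.** On each petal, $H_T$ is conformal in the coordinate $\Theta_T$, because every $h_N$ with $N\ge0$ is. Each petal contains exactly one zero of $\Theta_T$. By (5), the zeros in a cycle of $q$ petals give an attracting cycle of $g_T$ with multiplier $e^{-q/T}$. This cycle attracts the images of those petals.

Let $\mathcal B=\bigcup_kf^{-k}(\Pi)$ be the full parabolic basin. Since $F=f$ off $\Pi$, we also have $\mathcal B=\bigcup_kF^{-k}(\Pi)$. So $H_T(\mathcal B)$ is the full basin of the new attracting cycles. The boundary of a full attracting or parabolic basin is the Julia set, and hence
$$J(g_T)=\partial H_T(\mathcal B)=H_T(J(f)).$$
Off $\mathcal B$ we have $F=f$. On Fatou components outside $\mathcal B$, every $h_N$ is conformal. This proves conclusion 2 and the statement about basins in conclusion 3.

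Every $F$-orbit starting in $\{2T<\tau<\infty\}$ leaves that set. In $\Pi$ this follows from (5), and in $S$ it follows from $\zeta\circ F=\zeta+1$. So the cycles $H_T(\mathcal P)$ are topologically repelling, and therefore repelling [Mi, §8].

Finally, suppose that $f$ is a polynomial, and let $w$ be its original point at infinity. Then $H_T(w)$ is totally invariant under $g_T$. Postcompose $H_T$ with a rotation that returns $H_T(w)$ to $w$ and tends to the identity, and conjugate $g_T$ accordingly. This gives conclusion 4. ∎

## 6. Proof of Theorem B

### 6.1. Cases (b) and (c)

The map $f$ is *backward stable* at $x$ if, for every $\varepsilon>0$, some disc about $x$ has all its pullbacks of diameter at most $\varepsilon$. We use two published results.

- A rational map is backward stable at every Julia point that is neither parabolic periodic nor in the $\omega$-limit set of a recurrent critical point (Mañé [Ma]).
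- A polynomial with locally connected Julia set is backward stable away from its attracting and indifferent cycles (Blokh–Oversteegen [BO]).

In cases (b) and (c), $f$ is therefore backward stable at every point of $X$. We show that this implies tameness, by the usual construction of nice sets.

A sufficiently small simply connected domain has simply connected preimage components. Induction on the order gives (T2).

For (T1), let $O_r$ be the union of the discs of radius $r$ about the points of $X$.

*Claim. For small $r$, let $W$ be a pullback of order $k\ge1$ of a component of $O_{2r}$. If $W$ meets $O_r$, then $\operatorname{diam}W<r$.*

Take $w\in W\cap O_r$. The point $f(w)$ is near $\mathcal P$ and later reaches $O_{2r}$, so it lies in $S$. Follow it in $S$ for $m$ steps, until $\operatorname{Re}\zeta\in[-3,-2)$. Then $m+1<k$, so $f^{m+1}(W)$ is also a pullback of a component of $O_{2r}$.

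By backward stability, for small $r$ the set $f^{m+1}(W)$ lies in the unit $\zeta$-disc about $f^{m+1}(w)$. Hence $f(W)$ lies in the unit $\zeta$-disc about $f(w)$. At $p\in\mathcal P$ we have $\zeta\sim\mathrm{const}\cdot(z-p)^{-\nu}$ for some $\nu\ge1$. It follows that $\operatorname{diam}f(W)=o(\operatorname{dist}(f(w),\mathcal P))$ as $r\to0$. Near each point of $X$, the map $f$ is a power map in local coordinates. So $\operatorname{diam}W=o(r)$, which proves the claim.

Put $\mathcal E_k=\bigcup_{j=0}^kf^{-j}(O_r)$. We show by induction that every component of $\mathcal E_k$ meeting $O_r$ lies in $O_{2r}$. This is clear for $k=0$.

Assume it for $k$, and let $Y$ be a component of $f^{-1}(\mathcal E_k)$. Let $j\ge1$ be least with $f^j(Y)\cap O_r\ne\emptyset$. Then $f^j(Y)$ is a connected subset of $\mathcal E_k$, so it lies in $O_{2r}$. If $Y$ meets $O_r$, the claim gives $\operatorname{diam}Y<r$. Since $\mathcal E_{k+1}=O_r\cup f^{-1}(\mathcal E_k)$, this completes the induction.

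The same first-entry argument shows that every component of $\mathcal E_k$ lies in a pullback of a component of $O_{2r}$. Given $\varepsilon>0$, we can thus choose $r$ so that all components of the open set $\mathcal E=\bigcup_k\mathcal E_k$ have diameter at most $\varepsilon$.

Take the $\varepsilon$-neighbourhood of $\mathcal P$, and add all components of $\mathcal E$ that meet it. The boundary of the resulting open set misses $\mathcal E$, so it is safe. This proves (T1).

### 6.2. Case (a)

Only (T1) needs proof. We use the following results.

- **Kiwi [Ki, §§2–3].** Let $J$ be the connected Julia set of a polynomial without irrationally indifferent cycles. Removing a finite set of eventually periodic points from $J$ leaves finitely many components. Periodic points have trivial fibres: if $p\in J$ is periodic and $y\in J\setminus\{p\}$, then $p$ and $y$ lie in different components after removing some such finite set.
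- **Roesch–Yin [RY].** A bounded Fatou component of a polynomial that does not eventually map to a Siegel disc is a Jordan domain.
- **[Mi, §18].** For a connected polynomial Julia set, every external ray landing at an eventually repelling or parabolic point is eventually periodic.
- **Plane separation [Wh, Ch. VI, §3].** Let $C_1$ be compact and $C_2$ closed in the plane, with totally disconnected intersection. Given points of $C_1\setminus C_2$ and $C_2\setminus C_1$, some Jordan curve separates them and meets $C_1\cup C_2$ only in $C_1\cap C_2$.

Fix $p\in\mathcal P$. Let $K_p$ be its component in the filled Julia set $K(f)$, let $m$ be the period of $K_p$, and put $J_p=\partial K_p$. Let $G$ be the Green function of $f$.

For a small regular value $s$ of $G$, let $U'$ and $U$ be the components containing $K_p$ of $\{G<s\}$ and $\{G<d^ms\}$. Then $\Phi=f^m:U'\to U$ is polynomial-like, with connected filled Julia set $K_p$. By the straightening theorem [DH], it is conjugate to a polynomial with connected Julia set. That polynomial has no irrationally indifferent cycle, since being attracting, repelling or parabolic is a local topological invariant.

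After decreasing $s$, we may assume that the conjugacy is defined near $\overline U$. We use it to transport external rays to $\overline U$.

**Step 1: a small curve around $p$.** Let $\Delta$ be a small open disc about $p$. By Kiwi's theorem and the compactness of $J_p\setminus\Delta$, there is a finite set $Z\not\ni p$ of eventually periodic points such that the component $C$ of $J_p\setminus Z$ containing $p$ lies in $\Delta$. The set $C$ is open in $J_p$.

Apply plane separation to $\overline C$ and $(J_p\setminus C)\cup(\mathbb C\setminus2\Delta)$. We obtain a Jordan curve $\gamma_0\subset2\Delta$ that surrounds $p$ and meets $J_p$ only in $Z$.

Each end of an arc of $\gamma_0\setminus Z$ approaches a point $z\in Z$ through a component of $\mathbb C\setminus J_p$. We choose a preferred arc in the same access, which we call a *tail*. In the unbounded component, the tail is a terminal piece of an external ray. Such a ray exists by Lindelöf's theorem, and it is eventually periodic.

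A bounded component is a Fatou component of $f$ and a Jordan domain. Some iterate maps it, together with $z$, to a periodic component with a periodic boundary point. On the closure of that component, an iterate fixing the point is conjugate to a Blaschke product. There are two possibilities.

- The corresponding fixed point on the circle is repelling. Take an arc ending there that is invariant under the local inverse branch. Its forward orbit consists of finitely many images of the arc, together with the orbit of a compact subarc.
- It is the Denjoy–Wolff point, so the boundary point is parabolic. Take a forward invariant arc in an attracting petal.

Lift a terminal piece of this arc to get the tail at $z$. In both cases, the closure of the orbit of the tail meets $J(f)$ only in the orbit of $z$ and in parabolic periodic points. So the tail is safe if the orbit of $z$ misses $\mathcal P$.

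Two arcs in the same access can be joined, within their domain, arbitrarily near their common endpoint. We can therefore modify $\gamma_0$ in tiny discs about the points of $Z$ so that all its ends follow tails. The resulting closed curve $\gamma\subset2\Delta$ still has nonzero winding number about $p$, and still meets $J_p$ only in $Z$.

**Step 2: avoiding the other components of $K(f)$.** Take the closures of the components of $\{G<s\}$ in $U$ other than $U'$. Let $\mathcal D$ consist of these finitely many closed Jordan discs and all their pullbacks under $\Phi$.

The map $\Phi:U'\setminus K_p\to U\setminus K_p$ is a covering. Hence the members of $\mathcal D$ are disjoint closed discs, locally finite in $U\setminus K_p$, with uniformly bounded hyperbolic diameter there. Their Euclidean diameters therefore tend to zero as they approach $K_p$. Every point of $U\setminus K_p$ outside their interiors escapes to infinity under $f$.

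For a compact set $E\subset\overline U$, define the compact set
$$E^\sharp=\Big(E\setminus\bigcup_{Y\in\mathcal D}\operatorname{int}Y\Big)\ \cup\bigcup_{Y\in\mathcal D,\ Y\cap E\ne\emptyset}\partial Y.$$
Take the component of $\mathbb C\setminus\gamma$ containing $p$, and add the interiors of all members of $\mathcal D$ that meet $\gamma$. This gives an open neighbourhood $V^p$ of $p$, which is small if $\Delta$ is. Its boundary lies in $\gamma^\sharp$, so it meets $J(f)$ only in $Z$.

Let $t$ be a closed exterior tail at $z$. Let $\mathcal R$ be the part in $\overline U$ of the finitely many rays in its orbit, including their landing points. Then $\Phi(\mathcal R^\sharp\cap U')\subset\mathcal R^\sharp$, and $G\ge s$ on $\mathcal R^\sharp\setminus U'$. So the $f$-orbit of $t^\sharp$ lies in the closed set
$$\bigcup_{j<m}f^j(\mathcal R^\sharp)\ \cup\ \{G\ge s\}.$$
This set meets $J(f)$ only in the orbit of $z$. Hence $t^\sharp$ is safe if that orbit misses $\mathcal P$.

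Put $V=\bigcup_{p\in\mathcal P}V^p$. Let $Z_0$ be the finite set of points of $\partial V$ whose orbits meet $\mathcal P$. We have shown that every point of $\partial V\setminus Z_0$ has a safe relative neighbourhood in $\partial V$. Therefore *every compact subset of $\partial V\setminus Z_0$ is safe.*

**Step 3: removing $Z_0$.** Choose $k$ with $f^k(Z_0)\subset\mathcal P$. Choose a small open neighbourhood $\mathcal N$ of $Z_0$ whose boundary misses $f^{-k}(\mathcal P)$. We may assume that $\overline{V\cup\mathcal N}\subset\{\tau>4A\}$. Take $n$ so large that $\tau<n+A$ on $f^k(\partial\mathcal N)$.

Using the operation of §2.1, define
$$V^{(0)}=V,\qquad V^{(i+1)}=V\cup\big(\mathcal N\cap f^{-k}(V^{(i)}[n])\big).$$
These open sets increase and lie in $V\cup\mathcal N$. Their union $V^*$ contains $Z_0$ and satisfies
$$V^*=V\cup\big(\mathcal N\cap f^{-k}(V^*[n])\big).$$

The compact set $C_0=\partial V\setminus V^*$ misses $Z_0$, so it is safe. If $y\in\partial V^*\setminus C_0$, then $f^k(y)\in\partial(V^*[n])$ by the choice of $n$. By (2),
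$$f^{k+n}(y)\in\Pi\cup\partial V^*.$$

Thus an orbit starting in $\partial V^*$ returns to $\partial V^*$ every $k+n$ steps, unless it falls into $\Pi\cup C_0$. In particular it never meets $\mathcal P$, and so it never meets $X$. The compact set $\bigcup_{j<k+n}f^j(\partial V^*)$ therefore misses $X$.

The whole orbit of $\partial V^*$ lies in the union of this compact set, $\Pi$, and the orbit of $C_0$. So $\partial V^*$ is safe. Since $V\cup\mathcal N$ can be taken arbitrarily small, (T1) holds.

This proves Theorem B, and with it the Main Theorem. ∎

## References

- [BH] S. Bullett, P. Haïssinsky, *Pinching holomorphic correspondences*, Conform. Geom. Dyn. 11 (2007).
- [BO] A. Blokh, L. Oversteegen, *Backward stability for polynomial maps with locally connected Julia sets*, Trans. Amer. Math. Soc. 356 (2004).
- [CT] G. Cui, L. Tan, *Hyperbolic-parabolic deformations of rational maps*, Sci. China Math. 61 (2018); arXiv:1501.01385.
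- [Da] G. David, *Solutions de l'équation de Beltrami avec $\|\mu\|_\infty=1$*, Ann. Acad. Sci. Fenn. Ser. A I Math. 13 (1988).
- [DH] A. Douady, J. H. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. École Norm. Sup. 18 (1985).
- [GGP1] N. Gao, Y. Gao, W. Peng, *On the parabolic Fatou domains*, arXiv:2509.09914.
- [GGP2] N. Gao, Y. Gao, W. Peng, *Rigidity of simple parabolic maps*, arXiv:2608.22328.
- [GM] L. Goldberg, J. Milnor, *Fixed points of polynomial maps II: fixed point portraits*, Ann. Sci. École Norm. Sup. 26 (1993).
- [H1] P. Haïssinsky, *Chirurgie parabolique*, C. R. Acad. Sci. Paris 327 (1998).
- [H2] P. Haïssinsky, *Déformation J-équivalente de polynômes géométriquement finis*, Fund. Math. 163 (2000).
- [HT] P. Haïssinsky, L. Tan, *Convergence of pinching deformations and matings of geometrically finite polynomials*, Fund. Math. 181 (2004).
- [Ka] T. Kawahira, *Semiconjugacies between the Julia sets of geometrically finite rational maps*, Ergodic Theory Dynam. Systems 23 (2003).
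- [Ki] J. Kiwi, *Real laminations and the topological dynamics of complex polynomials*, Adv. Math. 184 (2004).
- [Ma] R. Mañé, *On a theorem of Fatou*, Bol. Soc. Brasil. Mat. 24 (1993).
- [Mi] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.
- [Mü] S. Müller, *Higher integrability of determinants and weak convergence in $L^1$*, J. Reine Angew. Math. 412 (1990).
- [PR] F. Przytycki, S. Rohde, *Porosity of Collet–Eckmann Julia sets*, Fund. Math. 155 (1998).
- [RL] J. Rivera-Letelier, *A connecting lemma for rational maps satisfying a no-growth condition*, Ergodic Theory Dynam. Systems 27 (2007).
- [RY] P. Roesch, Y. Yin, *Bounded critical Fatou components are Jordan domains for polynomials*, Sci. China Math. 65 (2022).
- [Wh] G. T. Whyburn, *Analytic Topology*, Amer. Math. Soc. Colloq. Publ. 28, 1942.
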